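\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}
\newcommand{\newpara}{\medskip\noindent\refstepcounter{thm}{\bf(\thethm)\;}}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\GSpin}{\mathbf{GSpin}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
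\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bF}{\breve{F}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{\textbf{Hasse Principle for Simply Connected Groups over Function Fields of Surfaces:\\ All Types and All Primes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Colliot-Th\'el\`ene, Parimala and Suresh on torsors under semisimple simply connected groups over the function field of a $p$-adic curve: such a torsor has a rational point as soon as it has a point over the completion at each divisorial valuation. Neither the type of the group nor the prime $p$ is restricted. The same holds over the fraction field, of characteristic zero, of a two-dimensional excellent henselian local domain with finite residue field. Along the way we show that $R$-equivalence is trivial on simply connected groups over two-dimensional local fields of mixed characteristic.
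\end{abstract}

{\bf MSC classes:} 11E72, 11E57, 20G15

\section{Introduction}

Over a number field, a torsor under a semisimple simply connected group is trivial if it is trivial over all completions. This paper is about the corresponding statement in dimension two.

\newpara\label{setting} Let $K$ be one of the following fields.
\begin{itemize}
\item The \emph{arithmetic case}: $K$ is the function field of a curve over a finite extension of $\Q_p$, whose ring of integers we denote by $A$.
\item The \emph{local henselian case}: $K$ is the fraction field of a two-dimensional excellent henselian local domain $A$ with finite residue field of characteristic $p$.
\end{itemize}
A \emph{model} of $K$ is a regular integral proper $A$-scheme with function field $K$. The codimension one points of the models define the set $\Omega_A$ of \emph{divisorial} valuations. We call a torsor or a cohomology class over $K$ \emph{locally trivial} if it is trivial over the completion $K_v$ for each $v\in\Omega_A$.

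\begin{conj}[\cite{CTPS}]\label{conj}
In the arithmetic case, a torsor under a semisimple simply connected $K$-group is trivial if it is trivial over the completions at all discrete valuations of $K$.
\end{conj}

\begin{ques}[\cite{Hu}]\label{ques}
Is the same true in the local henselian case?
\end{ques}

\newpara Quasi-split groups without factors of type $E_8$ were treated in \cite{CTPS}. Hu \cite{Hu} proved Conjecture~\ref{conj} for the types $B_n$ and $G_2$, for reduced groups of type $F_4$, for groups of type $C_n$ or $D_n$ attached to quaternion algebras, and for groups of type $A_n$ attached to algebras of square-free index (with $p\neq2$ for unitary groups of even index). He also obtained local henselian versions away from the torsion primes. Preeti \cite{Pre} independently obtained overlapping results. After the work of Parimala, Preeti and Suresh \cite{PPS, PS}, the conjecture is known for classical groups if $p\ne2$ in the types $B_n$, $C_n$, $D_n$, if $p\nmid n+1$ in type ${}^1A_n$, and if $p\nmid 2(n+1)$ in type ${}^2A_n$. Gille and Parimala \cite{GP2} proved the Hasse principle for retract rational groups that become inner over a Galois extension of degree prime to $p$, provided $p$ does not divide the order of the Weyl group.

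\medskip
Our main results are the following two theorems.

\begin{thm}\label{main1}
Let $K$ be the function field of a $p$-adic curve, with $p$ any prime, and let $G$ be any semisimple simply connected group over $K$. Then the map
\[
H^1(K,G)\longrightarrow\prod_{v\in\Omega_A}H^1(K_v,G)
\]
is injective. In particular, Conjecture~$\ref{conj}$ is true.
\end{thm}

\begin{thm}\label{main2}
The same holds in the local henselian case, for every $G$ and every $p$, if $K$ has characteristic zero.
\end{thm}

One of the two main steps is a purely local statement. By a \emph{$2$-local field} we mean a complete discretely valued field of characteristic zero with residue field of the form $\F_q(\!(t)\!)$.

\begin{thm}\label{main3}
If $G$ is a semisimple simply connected group over a $2$-local field $F$, then $G(F)/R=1$.
\end{thm}

\begin{remark}
Theorem~\ref{main1} covers all forms of $F_4$, $E_6$, $E_7$, $E_8$ and trialitarian $D_4$, and it covers wildly ramified groups, including those for $p=2$ and $p=3$. We do not address Question~\ref{ques} for fields $K$ of positive characteristic.
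\end{remark}

The other main step, Theorem~\ref{allval}, says that a locally trivial torsor is also trivial at the non-divisorial valuations. Section~\ref{sec2} collects known results and Section~\ref{sec3} studies the local fields involved. Both steps are carried out for classical groups in Section~\ref{sec4}, and for exceptional groups in Sections~\ref{sec5} and~\ref{sec6}. Section~\ref{sec7} concludes by patching.

The patching method is that of Harbater, Hartmann and Krashen \cite{HH, HHK}, and its link with $R$-equivalence comes from \cite{CT6} and \cite{GP1}. In type $A_n$ we adapt Wang's argument for $SK_1$ and the induction on the index used by Bayer-Fluckiger and Parimala. Kato's local class field theory, the norm principles of Gille and Merkurjev, and Bruhat--Tits theory are used throughout.

\section{Some reviews and basic tools}\label{sec2}

Apart from residue fields, all fields have characteristic zero. Simply connected groups are understood to be semisimple, and trialitarian $D_4$ counts as an exceptional type. We write $H^3(F)$ for $H^3(F,\Q/\Z(2))$.

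\subsection{The Rost invariant and $R$-equivalence}

\newpara\label{rost} For $G$ absolutely simple and simply connected, let $r:H^1(F,G)\to H^3(F)$ be the Rost invariant. It is compatible with twisting and has the following properties. In (b)--(d) the formulas hold up to a factor prime to the order of the Brauer class involved.

(a) Let $\prod_jR_{F_j/F}G_j\to G$ be a homomorphism which, over $\overline F$, identifies each simple factor with a subgroup generated by long root groups. Then the image of $(\xi_j)$ has Rost invariant $\sum_j\cor_{F_j/F}\,r(\xi_j)$ \cite[Part~2, \S9]{GMS}.

(b) For $G=\SL_1(D)$, the class of $c\in F^*$ has invariant $c\cup D$. If $\ind(D)$ is prime, then $c\cup D=0$ if and only if $c\in\Nrd(D^*)$ \cite[Thm.~24.4]{Su}.

(c) Let $G=\SU(h)$, with $h$ hermitian over an algebra $D$ with unitary $L/F$-involution $\tau$. The kernel of $H^1(F,G)\to H^1(F,\mathbf U(h))$ consists of the classes of the elements $z/\tau(z)$, $z\in L^*$. Such a class has invariant $\cor_{L/F}(z\cup D)$ \cite[Appendix]{PP}, and it is trivial if $z\in\Nrd(D^*)$ \cite[6.1]{Me}.

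(d) Let $G$ be simply laced, $\theta$ a Galois-fixed minuscule node, and $\beta_\theta$ the Tits algebra of its fundamental weight. The fundamental coweight of $\theta$ defines a central homomorphism $\mu_n\to G$, and the image of $c\in F^*/F^{*n}$ has invariant $c\cup\beta_\theta$ \cite{GQ, GM}.

\newpara\label{normpr} For a connected reductive group $M$, the $R$-trivial elements form a Zariski dense normal subgroup $RM(F)$ of $M(F)$, with quotient $M(F)/R$. Let $L/F$ be finite. The norm principle \cite{Gi97, Me} says that
\[
N_{L/F}\,\nu(RM(L))\subseteq\nu(RM(F))
\]
for every homomorphism $\nu$ from $M$ to a torus. It also holds for the connecting map $M(F)\to H^1(F,\mu)$ of a semisimple group $M=M_{\rm sc}/\mu$. Consequently, if $M_{\rm sc}(F)/R=1$, $M(L)/R=1$ and $[L:F]$ is prime to the order of $\mu$, then $M(F)/R=1$.

\subsection{Fields of cohomological dimension two}

Call a field $E$ \emph{admissible} if $\cd(E)\le2$ and index equals exponent over all finite extensions of $E$. Recall that reduced norms are surjective when $\cd(E)\le 2$ \cite[Thm.~24.8]{Su}.

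\begin{thm}[{\cite[Thms.~1.2, 2.1, 4.5, Cor.~4.6]{CTGP}}]\label{ctgp}
Let $\cd(E)\le2$, and let $G$ be a simply connected $E$-group with centre $Z$ and no factor of type $E_8$.

{\rm(i)} If index equals exponent for $2$-primary and $3$-primary algebras over all finite extensions of $E$, then $H^1(E,G)=1$.

{\rm(ii)} If $E$ is admissible, then $H^1(E,G/Z)\to H^2(E,Z)$ is bijective. If moreover $G$ is absolutely simple and isotropic, then $G(E)$ is generated by the root groups.
\end{thm}

\begin{lemma}\label{circled}
Let $E$ be admissible and $G$ as above. A Galois-stable set $\Theta$ of nodes is circled in the Tits index of $G$ if and only if the Tits algebras of its fundamental weights are split.
\end{lemma}
\begin{proof}
Necessity holds over any field. Conversely, let $G^*$ be the quasi-split inner form of $G$, let $t\in H^2(E,Z)$ be the class defining $G$, and let $M\subseteq G^*$ be the Levi subgroup obtained by deleting $\Theta$. Write $Z_M$ for its centre. By hypothesis $t$ dies in $H^2(E,M/M_\der)$. So its image in $H^2(E,Z_M)$ comes from the centre of $M_\der$, and by Theorem~\ref{ctgp} it is the boundary of some $\eta\in H^1(E,M/Z_M)$. As $t$ dies in $H^2(E,Z_M/Z)$, the class $\eta$ lifts to $H^1(E,M/Z)$. The torus $Z_M/Z$ is quasi-trivial, so the boundary of the lift is $t$. By Theorem~\ref{ctgp} again, $G$ is the twist of $G^*$ by this lift.
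\end{proof}

\begin{lemma}\label{e8}
Let $E$ be henselian for a real valuation whose residue field has characteristic $p$ and cohomological dimension $\le1$. If $\cd(E)\le2$, then every $E$-group $G$ of type $E_8$ is split and $H^1(E,G)=1$.
\end{lemma}
\begin{proof}
Let $E_1$ be the union of all towers of cyclic extensions of degree $2$, $3$ or $5$ over $E$. Then $E_1^*$ is $\ell$-divisible for $\ell=2,3,5$, and this gives $\cd_\ell(E_1)\le1$. Indeed, for $\ell\ne p$ the value group is $\ell$-divisible. For $\ell=p$ the completion is perfectoid, so it has the Galois group of a field of characteristic $p$. Hence every torsor under the split group of type $E_8$ is trivial over $E_1$ \cite[Thm.~$4''$]{Se}. Over a field of cohomological dimension $\le2$, such a torsor is trivial if it becomes so over a cyclic extension of degree $2$, $3$ or $5$ \cite[Thm.~11]{Gi01}. Descend along a finite tower.
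\end{proof}

\section{The local fields}\label{sec3}

\newpara\label{kato} Let $F$ be a $2$-local field. Kato \cite{Ka1, Ka2} proved the following.
\begin{itemize}
\item[(F1)] $\cd(F)\le3$, and for $L/F$ finite there are isomorphisms $\inv:H^3(L)\to\Q/\Z$ commuting with corestriction. Thus restriction multiplies $\inv$ by the degree.
\item[(F2)] Index equals exponent over every finite extension of $F$.
\item[(F3)] If $\alpha\in\Br(F)$ and $F^*\cup\alpha=0$, then $\alpha=0$.
\end{itemize}
By (F1) and (F2), an algebraic extension of $F$ whose degree is divisible by every integer is admissible.

\subsection{Valuations with algebraic residue field}

\newpara\label{val} Until Section~\ref{sec7}, $K$ is a finite extension of $\Q_p(x)$ or of $\mathrm{Frac}\,\Z_p[\![x]\!]$. Let $w$ be a real valuation of $K$ that dominates $A$ and whose residue field $k$ is algebraic over $\F_p$. Let $\Gamma$ be its value group, $K^h$ the henselization and $F=K_w$ the completion. Finite extensions of $F$ are of the same kind.

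Since $\Z_p[x]$ is dense in $\Z_p[\![x]\!]$, in both cases $F$ is the completion of a henselian field $F_0$ algebraic over $\Q_p(x)$. The fields $F$ and $F_0$ have the same Galois group. So $\cd(F)\le3$, and quadratic forms of rank $>8$ over $F$ are isotropic \cite{Le}. The maximal unramified extension $F_0^\nr$ is a $C_2$ field by Lang's theorem. Hence $\cd(F^\nr)\le2$, and index equals exponent for $2$-primary and $3$-primary algebras over $F^\nr$ \cite[Thm.~6.2]{Ar}.

\begin{lemma}\label{h3}
The rule $\chi\otimes(w(a)\wedge w(b))\mapsto\chi\cup a\cup b$ defines a surjection $H^1(k,\Q/\Z)\otimes\bigwedge^2\Gamma\to H^3(F)$.
\end{lemma}
\begin{proof}
The map is well defined because units are norms from unramified extensions. Let $k'$ be the algebraic closure of $\Q_p$ in $F_0$ and let $M=(F_0\overline\Q_p)^*/\text{torsion}$. Tsen's theorem and the Hochschild--Serre spectral sequence give $H^3(F_0)=H^2(k',M\otimes\Q/\Z(1))$. A given class comes from a Galois lattice $M_0\subseteq M$, and it is defined over a $p$-adic field $k''\subseteq k'$ whose Galois group acts on $M_0$ with the same image. Let $M_1$ be the sublattice of invariants. Then $M_0/M_1$ is the cocharacter lattice of an anisotropic torus, whose $H^2$ vanishes by Tate--Nakayama duality. So the class comes from $\Br(k'')\otimes M_1$. Now $\Br(k'')$ is divisible and consists of classes $\chi\cup\pi$ with $\chi$ unramified, and each element of $M_1$ has a multiple coming from $F_0^*$.
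\end{proof}

\begin{lemma}\label{descent}
Let $\alpha\in\Br(F)$. If $n\alpha=0$ and $m=\ind(\alpha_{F^\nr})$ divides $n$, then $\ind(\alpha)$ divides $n$.
\end{lemma}
\begin{proof}
Let $D$ be the division algebra of $\alpha$. Its residue algebra is a cyclic field extension of $k$, of degree $f$ say, which lifts to an unramified subfield $F'\subseteq D$. The centralizer $D'$ of $F'$ remains a division algebra, with the same value group, over $F^\nr$. So $\deg D'=m$ and $\ind(\alpha)=fm$, and $w(D'^*)=\frac1m\Gamma$ because reduced norms are surjective over $F^\nr$.

Let $z\in D^*$ induce a generator of $\mathrm{Gal}(F'/F)$. Units act trivially on the residue field, so $w(z)$ has order $f$ modulo $\frac1m\Gamma$. Taking the $m$-th exterior power over $F'$ shows that $m\alpha$ is the class of the cyclic algebra $(F'/F,\Nrd_{D'}(z^f))$. Thus $\Nrd_{D'}(z^f)^{n/m}$ is a norm from $F'$. Hence $nw(z)\in\Gamma$, and $f$ divides $n/m$.
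\end{proof}

\begin{prop}\label{rankone}
If $\Gamma\otimes\Q$ has dimension $1$, then $H^1(F,G)=1$ for every simply connected $F$-group $G$.
\end{prop}
\begin{proof}
Lemma~\ref{h3}, applied to all finite extensions, gives $\cd(F)\le2$. Now use Lemma~\ref{descent}, Theorem~\ref{ctgp}(i) and Lemma~\ref{e8}.
\end{proof}

\subsection{Monomial valuations}

\newpara\label{mono} Otherwise $\Gamma\otimes\Q$ has dimension $2$, and we call $w$ and $F$ \emph{monomial}. We may replace $K$ by a finite extension inside $K^h$; this does not change $F$ and preserves local triviality. We refer to this as \emph{enlarging} $K$.

Take a model on which the divisors of two functions with independent values have normal crossings. At its centre, $w$ is then the monomial valuation for a pair of regular parameters with weights $(1,\rho)$, where $\rho$ is irrational. So $\Gamma=\Z^2$ and $k=\F_q$. Finite extensions of $F$ have no defect \cite{Ku}.

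For $\rho'>0$, order $\Z^2$ lexicographically by $(i+j\rho',j)$. This gives a monomial valuation $w_{\rho'}:K^*\to\Z^2$ with residue field $\F_q$. If $\rho'$ is irrational, let $F(\rho')$ be the completion. If $\rho'$ is rational, $w_{\rho'}$ refines a divisorial valuation $v$, and we let $F(\rho')\supseteq K_v$ be the associated $2$-local field. For fixed $a\in K^*$, the element $w_{\rho'}(a)\in\Z^2$ is constant for $\rho'$ near $\rho$.

\begin{lemma}\label{spread}
Let $D$ be a finite-dimensional $K$-algebra such that $D_F$ is a division algebra of ramification index $\dim_KD$ over $F$. For $\rho'$ near $\rho$, $D_{F(\rho')}$ is a division algebra with the same value group in $\Q^2$, and finitely many given elements of $D$ keep their values.
\end{lemma}
\begin{proof}
Choose elements $e_\gamma\in D$ whose values $\gamma$ represent the value group modulo $\Gamma$. They form a basis, and $w(\sum a_\gamma e_\gamma)=\min(w(a_\gamma)+\gamma)$. The expansion of $e_\gamma e_\delta$ has a unique term of least value, and this value is $\gamma+\delta$. These finitely many conditions persist for $\rho'$ near $\rho$. The same formula therefore defines a valuation on $D_{F(\rho')}$.
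\end{proof}

\begin{prop}\label{monoprop}
Let $F$ be monomial.

{\rm(i)} $F$ satisfies {\rm(F1)} and {\rm(F2)}, and $F^\nr$ is admissible.

{\rm(ii)} Every locally trivial class in $H^3(K)$ dies in $H^3(F)$.

{\rm(iii)} A locally trivial torsor $X$ over $K$ has points over $F(\rho')$ for irrational $\rho'$ arbitrarily close to $\rho$.
\end{prop}
\begin{proof}
Let $w(a),w(b)$ be a basis of $\Gamma$. We claim that $\chi\cup a\cup b\neq0$ for unramified $\chi\ne0$. We may assume that $\chi$ has prime order $\ell$. The reduced norms of the algebra $\chi\cup a$ have values in $\Z w(a)+\ell\Gamma$, so $b$ is not one of them, and (\ref{rost})(b) gives the claim.

(i) By the claim and Lemma~\ref{h3}, $H^3(F)\cong\Q/\Z$. Once an orientation of $\Gamma\otimes\Q$ is fixed, restriction to $L$ is multiplication by $ef=[L:F]$. This gives (F1).

Let $D$ be a central division algebra of degree $n$ over $F^\nr$. Its value group is $\frac1n\Gamma$. After replacing $K$ by a finite extension inside $F^\nr$, the algebra $D$ is defined over $K$, has the same exponent there, and satisfies the hypothesis of Lemma~\ref{spread}. It then has index $n$ over a $2$-local field $F(\rho')$. So its exponent is $n$, and $F^\nr$ is admissible. Lemma~\ref{descent} gives (F2).

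(ii) After enlarging $K$, the class equals $\chi\cup a\cup b$ over $K$. It vanishes over $F(\rho')$ for rational $\rho'$. For $\rho'$ near $\rho$ the proof of the claim applies to $F(\rho')$, so $\chi=0$.

(iii) Let $v$ be the divisorial valuation attached to a rational $\rho_0$ near $\rho$. Then $X$ has a point over the henselization at $v$, hence over $K[T]/(P)$ for an irreducible $P$ with a root in $K_v$. After a translation of $T$, the Newton polygon of $P$ for $v$ has a segment of length one. This remains so for $\rho'$ near $\rho_0$, and then $P$ has a root in $F(\rho')$.
\end{proof}

\subsection{Two lemmas on norms}

Here $F$ is $2$-local or monomial. For $B\subseteq\Br(F)$ put $B^\perp=\{c\in F^*\mid c\cup B=0\}$.

\begin{lemma}\label{single}
If $B\subseteq\Br(F)$ is a finite subgroup, each $c\in B^\perp$ is a norm from a finite extension that splits $B$.
\end{lemma}
\begin{proof}
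Take $\alpha\in B$ of prime order. By (F2) and (\ref{rost})(b), $c=N_{L/F}(b)$ with $\alpha_L=0$. Corestriction is injective on $H^3$, so $b\in(B_L)^\perp$. Use induction on $|B|$.
\end{proof}

\begin{lemma}\label{quad}
Let $L/F$ be quadratic and let $\alpha\in\Br(L)$ satisfy $\cor_{L/F}\,\alpha=0$. Then $F^*$ is generated by the norms from the finite extensions $E/F$ with $\alpha_{L\otimes E}=0$.
\end{lemma}
\begin{proof}
For $c\in F^*$ we have $c\cup\alpha=0$ by (F1). Lemma~\ref{single} over $L$ shows that $c^2=N_{L/F}(c)$ is a norm of the required kind. So we may pass to an extension of odd degree and assume that $\alpha$ has order $2^m$. We use induction on $m$. For $m\ge1$, the class $2^{m-1}\alpha$ is the restriction of some $\beta\in H^2(F,\Z/2)$.

Let $\chi$ be the character of $L/F$. The nonzero class of $H^3(F,\Z/2)$ dies over $L$, so it lies in $\chi\cup H^2(F,\Z/2)$. Hence the $c$ with $\chi\cup c\cup F^*=0$ form a proper subgroup of $F^*$. It suffices to treat an element $c$ outside this subgroup. Adding a suitable $\chi\cup a$ to $\beta$, we may assume $c\cup\beta=0$. Then $c=N_{E/F}(b)$ with $\beta_E=0$. The field $E$ does not contain $L$, since $\chi\cup c\neq0$. Apply the induction hypothesis to $b\in E^*$.
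\end{proof}

\section{Groups of classical type}\label{sec4}

\begin{thm}\label{classical}
Let $G$ be an absolutely simple simply connected $F$-group of classical type.

{\rm(i)} If $F$ is monomial, the Rost invariant of $G$ has trivial kernel.

{\rm(ii)} If $F$ is $2$-local, then $G(F)/R=1$.
\end{thm}

\subsection{Groups of type ${}^1A_n$}

Let $G=\SL_m(D)$ with $D$ a division algebra. Part (i) follows from Lemma~\ref{single}. For (ii), recall that $G(F)/R=SK_1(D)$. Let $x\in D$ have reduced norm $1$. By the usual transfer arguments we may assume that $n=\deg D$ is a power of a prime $\ell$, and that $x$ lies in the centralizer $D'$ of a cyclic subfield $F'$ of degree $\ell$. Let $z\in D^*$ induce a generator $\sigma$ of $\mathrm{Gal}(F'/F)$, and write $\Nrd_{D'}(x)=\sigma(b)/b$.

By (F2) and (F3), $\inv(F^*\cup D)=\frac1n\Z/\Z$. The restriction of this group to $F'$ is $\frac\ell n\Z/\Z$, which contains $\inv(b\cup D')$. After multiplying $b$ by an element of $F^*$ we thus have $b\cup D'=0$, so $b=\Nrd_{D'}(y)$. Then $x[z,y]^{-1}$ has reduced norm $1$ in $D'$. By induction on $n$ it is a product of commutators.

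\subsection{Groups of type ${}^2A_n$}

Let $G=\SU(h)$, where $h$ is hermitian over a division algebra $D$ with a unitary $L/F$-involution $\tau$, and $L=F(\sqrt\delta)$. By a \emph{determinant} of a hermitian form we mean the reduced norm of a Gram matrix.

\begin{lemma}\label{det}
Every element of $F^*$ is a determinant of a hermitian form of even rank over $(D,\tau)$.
\end{lemma}
\begin{proof}
Determinants form a group, and the parity of the rank can be changed by adding $\langle1\rangle$. By Lemma~\ref{quad} it is enough to treat $N_{E/F}(b)$, where $L\otimes E$ splits $D$. If $E\supseteq L$, this norm is $\Nrd(\tau(a)a)$ for some $a\in D^*$. Otherwise, embed $LE$ in an algebra $\mathrm M_r(D)$ of degree $[E:F]$. The involution of $LE/E$ extends to $\mathrm{Int}(u)\circ{}^t\tau$ with $u$ hermitian \cite[4.14]{KMRT}. Then $bu\perp u^{-1}$ is hermitian of determinant $N_{E/F}(b)$.
\end{proof}

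By \cite[Thm.~5.4]{CM}, $G(F)/R=\Sigma'/\Sigma$. Here $\Sigma'=\{x\in D^*\mid\Nrd(x)\in F^*\}$, and $\Sigma$ is generated by the symmetric elements. The group $\Sigma$ contains $[D^*,D^*]$ \cite[17.26]{KMRT}, which for $F$ $2$-local is the kernel of $\Nrd$. Lemma~\ref{det} and diagonalization give $\Nrd(\Sigma)=F^*$. This proves (ii).

\begin{prop}\label{hyp}
Let $F$ be monomial and let $\mathbb H$ be a hyperbolic form over $(D,\tau)$. If $\xi\in H^1(F,\SU(\mathbb H))$ has $r(\xi)=0$, then its underlying form $f$ is hyperbolic.
\end{prop}
\begin{proof}
Extensions of odd degree are harmless \cite[6.18]{KMRT}. So we assume that $\ind(D)$ is a power of $2$ and use induction on it. If $D=L$, the trace form of $f$ lies in $I^3(F)$ and has trivial Arason invariant, so it is hyperbolic. If $D\ne L$, then after an extension of odd degree $D$ contains a field $F'L$ with $F'=F(\sqrt a)\neq L$ quadratic. By induction $f_{F'}$ is hyperbolic.

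Put $F''=F(\sqrt{a\delta})$ and define $s:F''\to F$ by $s(1)=0$, $s(\sqrt{a\delta})=1$. The transfer $s_*$ sends forms over $D\otimes_FF''$ to forms over $D$, and it sends extended forms to hyperbolic ones. A transfer has the skew-adjoint endomorphism $\sqrt{a\delta}/\sqrt\delta$ of square $a$, so it is hyperbolic over $F'$.

We claim that $f$ is Witt equivalent to a transfer $s_*(f_0)$. Let $x+y\sqrt a$ be an isotropic vector for the anisotropic part of $f$. Put $u=f(y,y)$ and $v=f(y,x\sqrt\delta)$. The Gram matrix of $(y,x\sqrt\delta)$ is $\bigl(\begin{smallmatrix}u&v\\ v&a\delta u\end{smallmatrix}\bigr)$. So these vectors span the transfer of the nonsingular quotient of $\langle v+u\sqrt{a\delta}\rangle$. Splitting it off and repeating proves the claim.

As $f$ has even rank, the module of $f_0$ is free over $D\otimes F''$, and we may assume that it has even rank. If $b$ is a determinant of $f_0$, then $N_{F''/F}(b)$ is one of $s_*(f_0)$, so it is a norm from $L$. Hence $b\in F^*\cdot N_{F''L/F''}((F''L)^*)$ \cite[2.13]{EL}. By Lemma~\ref{det} we can add an extended form to $f_0$ so that $b$ becomes a norm from $F''L$. Then $f_0$ lifts to a class $\xi_0$ for the special unitary group of a hyperbolic form.

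The transfer of $\xi_0$ lifts $s_*(f_0)$ and has Rost invariant $\cor\,r(\xi_0)$. Comparing it with $\xi$ by (\ref{rost})(c), we find $\inv\,r(\xi_0)\in\inv(L^*\cup D)$.

For $z\in L^*$, a form $g$ of even rank and determinant $N_{L/F}(z)$ defines a class $\zeta=(g,z)$ of the same sort over $F$. Over $L$ it becomes the class of $z^{\pm1}$ in $L^*/\Nrd(D^*)$. By (F1), $\inv\,r(\zeta_{F''})=\inv\,r(\zeta_L)$, and this takes every value in $\inv(L^*\cup D)$. So we can choose $z$ with $r(\xi_0\perp\zeta_{F''})=0$. Since $D\otimes F''$ has smaller index, $f_0\perp g_{F''}$ is hyperbolic. Hence so is $f$.
\end{proof}

Now let $\xi\in H^1(F,G)$ have $r(\xi)=0$ and underlying form $h'$. The proposition applies to $h'\perp-h$ and gives $h'\cong h$. By (\ref{rost})(c) and (F1), $\xi$ is the class of some $z/\tau(z)$ with $z\cup D=0$. Then $z\in\Nrd(D^*)$, so $\xi$ is trivial. This proves (i).

\subsection{Groups of type $B_n$, $C_n$ or $D_n$}

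By (F2), $G$ is attached to a form $h$ over an algebra $D$ which is $F$ or a quaternion division algebra.

\begin{proof}[Proof of Theorem~$\ref{classical}${\rm(i)}]
We follow \cite[\S\S3--5]{Hu}. Let $r(\xi)=0$ and let $h'$ be the form of $\xi$. The Arason invariant is injective on $I^3(F)$. This settles type $C_n$, by means of trace forms, and gives $h'\cong h$ for quadratic forms. The spinor norm of a quadratic form of rank $\ge5$ is surjective, since forms of rank $>8$ are isotropic. This settles the case $D=F$.

Let $G=\Spin(h)$ with $D$ a quaternion algebra. The form $h'\perp-h$ has trivial discriminant, Clifford invariant and Rost invariant, so it is hyperbolic over each quadratic subfield $E\subseteq D$. By the exact sequence of Parimala, Sridharan and Suresh, it comes from a hermitian form over such an $E/F$. The remainder of the proof of \cite[Prop.~5.2]{Hu} uses only $\cd_2\le3$. It modifies this form until its discriminant and Rost invariant vanish, and yields $h'\cong h$. So $\xi$ comes from some $c\in H^1(F,\mu_2)$ \cite[Lemma~7.11]{BP}. By (\ref{rost})(d), $c\cup D=0$. Hence $c$ is a norm from a splitting field of $D$, over which the spinor norm is surjective. By \cite[6.2]{Me}, $c$ is a spinor norm, and $\xi$ is trivial.
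\end{proof}

\newpara\label{long} In any simply connected group, each element is $R$-equivalent to a regular semisimple one. The latter lies in a maximal torus, hence in the simply connected subgroup generated by the long root groups of this torus. This reduces the vanishing of $G(F)/R$ to simply laced groups.

\begin{proof}[Proof of Theorem~$\ref{classical}${\rm(ii)}]
It remains to treat $G=\Spin(h)$ of type $D_n$, $n\ge4$. The \emph{degree} of a nonsingular subspace is its rank times $\deg D$. Let $\nu:\GSpin(h)\to\Gm$ be the spinor norm on the special Clifford group. This group is rational, so $Q=\GSpin(h)(F)/RG(F)$ is abelian. By the theorems of Cartan and Dieudonn\'e, $Q$ is generated by the groups $\GSpin(U)(F)$ with $U$ of degree $2$. If $U$ has discriminant $d$, this group is $F(\sqrt d)^*$, the map $\nu$ is the norm, and $F(\sqrt d)$ splits $D$. So $\nu(Q)\subseteq D^\perp$.

There is a subspace $V$ of degree $4$ with $\nu(\GSpin(V)(F))=\nu(Q)$. Indeed, suppose that some $V$ has nontrivial discriminant, and let $C_0$ be its even Clifford algebra. Then $\cor\,C_0=D$ and $\nu(\GSpin(V)(F))=F^*\cap\Nrd(C_0^*)$ \cite[\S15.B]{KMRT}, which is $D^\perp$ by (F1). If no such $V$ exists, then orthogonal subspaces of degree $2$ have equal discriminants. Two subspaces of degree $2$ in general position are orthogonal to a third, so all have the same discriminant, and any $V$ will do.

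Let $\gamma\in\GSpin(U)(F)$. After conjugation we may assume that $U+V$ is nonsingular of degree $6$. Choose $\gamma'\in\GSpin(V)(F)$ with $\nu(\gamma')=\nu(\gamma)$. Then $\gamma^{-1}\gamma'$ lies in $\Spin(U+V)(F)$, a group of type $A_3$, so it is $R$-trivial. Hence $\GSpin(V)(F)$ maps onto $Q$, and $\Spin(V)(F)$ maps onto $G(F)/R$. As $\Spin(V)$ has type $A_1\times A_1$, we are done.
\end{proof}

\section{Exceptional groups: $R$-equivalence}\label{sec5}

\subsection{Structure over the maximal unramified extension}

\newpara\label{table} Let $F$ be $2$-local or monomial, with valuation ring $\cO$ (for the discrete valuation in the first case). Let $\bF$ be the completion of $F^\nr$ and $\breve\cO$ its valuation ring. The field $\bF$ is admissible. Let $G$ be an absolutely simple simply connected $F$-group of exceptional type. For a maximal split torus $S$ of $G_{\bF}$, let $H$ and $N$ be its centralizer and normalizer, and $\Phi$ its root system.

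By Lemmas~\ref{circled} and~\ref{e8}, either $G_{\bF}$ is quasi-split or it appears in the following table (in Bourbaki's numbering).
\[
\begin{array}{c|c|c|c}
\text{type}&\text{circled nodes}&\Phi&H_\der\\ \hline
D_4&2&BC_1&3A_1\\
E_6&2,4&G_2&2A_2\\
E_7&1,3,4,6&F_4&3A_1
\end{array}
\]
In each row $H_\der$ is a product of Weil restrictions of groups $\SL_1(D)$ with $D$ a division algebra.

The first row requires $p=2$. Indeed, the three outer nodes are permuted transitively over $F$, so their Tits algebras are all nonsplit, and their corestriction to $\bF$ is zero. For $p\ne2$ this is impossible, since the $2$-torsion of the Brauer group has the same order, at most $2$, for all finite extensions of $\bF$. As wild inertia is normal, $G_{\bF}$ then becomes inner over an extension of degree $1$ or $3$, with the same circled node.

\newpara\label{building} The group $G_{\bF}$ has a Bruhat--Tits building $\cB$, on which $\mathrm{Gal}(F^\nr/F)$ acts. See \cite{BT} for quasi-split and classical groups, and \cite{MSV, St2} for exceptional ones. (In the first row of the table, one can restrict the valuation of the root datum from the extension just mentioned.) Let $\cA$ be the apartment of $S$ and $H_b$ the maximal bounded subgroup of $H(\bF)$. A nontrivial element of a root group fixes a half of $\cA$, whose boundary is a \emph{wall}. For $x\in\cA$, let $U_x$ be generated by the elements of root groups that fix $x$. We use the following facts.
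\begin{itemize}
\item[(B1)] Any two points lie in an apartment. Any apartment can be carried to any other by an element of $G(\bF)$ that fixes their intersection pointwise.
\item[(B2)] The stabilizer $P_x$ is bounded and equals $U_x\cdot(N(\bF)\cap P_x)$.
\item[(B3)] The group $\wt W=N(\bF)/H_b$ acts faithfully on $\cA$. The reflection in a wall through $x$ lifts to $U_x$. The reflections in walls generate $\wt W$, because the root groups generate $G(\bF)$.
\item[(B4)] A bounded group of automorphisms of an affine building fixes a point if the valuation is discrete, or if the group is finitely generated \cite{St1}.
\end{itemize}

In the rest of this section $F$ is $2$-local with residue field $\kappa$.

\begin{lemma}\label{move}
If $G$ is anisotropic, each element of $G(F)$ is $R$-equivalent to an element of $H(F)$, for some $S$ as above that is defined over $F$.
\end{lemma}
\begin{proof}
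The group $G(F)$ is bounded. Among the points of $\cB$ fixed by $G(F)$ and by the Galois group, choose $x$ with $P_x$ maximal. In a faithful representation of $G$, choose a lattice stable under $P_x$ and the Galois group. By (B4) and maximality, its stabilizer is $P_x$. Group smoothening \cite[7.1]{BLR} gives a smooth affine $\cO$-model $\cG$ of $G$ with $\cG(\breve\cO)=P_x$ and $\cG(\cO)=G(F)$. Let $\mathsf G$ be its special fibre. Let $\mathsf G_t$ be the subgroup generated by the $\kappa$-tori; its formation commutes with field extension \cite[A.2.11]{CGP}.

Let $S_0$ be the torus of an apartment through $x$. It extends to a subtorus of $\cG_{\breve\cO}$. Its reduction $\mathsf S_0$ is a maximal torus, because tori lift. By (B2) and (B3), $P_x$ is generated by $U_x$ and elements centralizing $S_0$. The generators of $U_x$ are products of commutators with $S_0(\breve\cO)$. Hence $\mathsf G=\mathsf G_t\cdot Z(\mathsf S_0)$, where $Z$ denotes the centralizer.

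Call $z\in\mathsf G$ \emph{regular} if it centralizes a maximal torus $\mathsf S$ and $\mathrm{Ad}(z)-1$ is invertible on $\mathrm{Lie}\,\mathsf G/\mathrm{Lie}\,Z(\mathsf S)$. Then $\mathsf S$ is central in the connected centralizer of the semisimple part of $z$, so it is the only maximal torus centralized by $z$. The scheme of pairs formed by a subtorus of $\cG$ of rank $\dim S_0$ and an element centralizing it is smooth \cite[XI]{SGA3}. Regularity says that its projection to $\cG$ is \'etale at $(\mathsf S,z)$. So regularity is an open condition. By Hensel's lemma, an element of $\cG(\cO)$ with regular reduction centralizes an $\cO$-torus of rank $\dim S_0$.

Every coset $z\mathsf S_0$ with $z\in Z(\mathsf S_0)$ contains regular elements, and hence so does every coset of $\mathsf G_t$. Finally, the reduction of $RG(F)$ has Zariski closure containing $\mathsf G_t$, since every $\kappa$-torus lifts to a torus $T$ and $T(F)/R$ has finite exponent. So each class in $G(F)/R$ contains an element with regular reduction.
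\end{proof}

\subsection{Subgroups of maximal rank}

\newpara\label{tilde} We prove Theorem~\ref{main3} by induction on $\dim G$, for all $2$-local fields at once. By (\ref{long}) and Theorem~\ref{classical} we may assume that $G$ is of type $E_6$, $E_7$, $E_8$ or trialitarian $D_4$.

Let $M\subsetneq G$ be a connected reductive subgroup of maximal rank. A surjection from a permutation lattice $P$ onto the algebraic fundamental group $\pi_1(M)$ defines an extension $\wt M$ of $M$ by a central torus, with $\pi_1(\wt M)=P$. If the kernel of $P\to\pi_1(M)$ is a permutation lattice, then $\wt M(F)\to M(F)$ is onto. The group $\wt M_\der$ is simply connected, and the quotient map $\nu:\wt M\to C$ has as target the quasi-trivial torus with cocharacter lattice $P$. Put $\cN=\nu(R\wt M(F))$. By induction, $g\in\wt M(F)$ is $R$-trivial as soon as $\nu(g)\in\cN$.

Let $\lambda$ be a basis element of $P$, with field of definition $F_\lambda$. Then $F_\lambda^*$ is a factor of $C(F)$. The dominant minuscule cocharacter of $\wt M$ lifting $\lambda$ singles out a set $\Theta$ of nodes, at most one in each component of the Dynkin diagram. If $\Theta$ is circled over a finite extension $L/F_\lambda$, then $\lambda$ lifts to a cocharacter of $\wt M_L$. In that case $N_{L/F_\lambda}(L^*)\subseteq\cN$ by (\ref{normpr}).

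\begin{lemma}\label{normlemma}
{\rm(i)} If a finite extension $L/F_\lambda$ splits the Tits algebras $\beta_\theta$, $\theta\in\Theta$, then $N_{L/F_\lambda}(L^*)\subseteq\cN$.

{\rm(ii)} Suppose that the basis of $P$ is the orbit of $\lambda$ and that each $F$-simple factor of $\wt M_\der$ contains at most one node of $\Theta$. Then $\wt M(F)/R=1$.
\end{lemma}
The second condition in (ii) is automatic if all the factors are absolutely simple.
\begin{proof}
(i) The group $L^*$ is generated by uniformizers $b$, and $b$ is a norm from $L_n=L(\sqrt[n]{-b})$. For compatible roots, the union of the $L_n$ is admissible. By Lemma~\ref{circled}, $\Theta$ is circled over some $L_n$.

(ii) Each node of $\Theta$ is defined over $F_\lambda$. Let $c\in F_\lambda^*$ lie in $\nu(\wt M(F))$, so that the $\wt M_\der$-torsor $\nu^{-1}(c)$ is trivial. This torsor comes from the centre. By (\ref{rost})(d), its Rost invariant in the factor containing $\theta$ is a corestriction of $c\cup\beta_\theta$. So $c\cup\beta_\theta=0$ for all $\theta$, by (F1). Lemma~\ref{single} and (i) give $c\in\cN$.
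\end{proof}

\subsection{Proof of Theorem \ref{main3}}

\emph{Isotropic groups.} The trialitarian case holds over any field \cite{Pra}. In the other cases, $G(F)$ is generated by unipotent elements and $M(F)$, where $M$ is a Levi subgroup of a maximal parabolic $F$-subgroup. In outer type $E_6$, Tits' tables allow us to take $M_\der$ of type $A_5$ or $D_4$. So Lemma~\ref{normlemma}(ii) applies with $\wt M=M$.

\medskip
From now on $G$ is anisotropic. By Lemma~\ref{move} we must show that $H(F)\subseteq RG(F)$ when $S$ is defined over $F$.

\medskip
\emph{Case 1: $G_{\bF}$ is split.} Here $H=S$. Let $x\in\cA$ be Galois-fixed, and let $M\supseteq S$ correspond to the roots of the walls through $x$. The point $x$ is hyperspecial for $M$, so $M$ has a reductive $\cO$-model. Its special fibre is anisotropic over the local field $\kappa$, hence has only factors of type $A$. Thus $M\neq G$.

Choose an alcove with $x$ in its closure, and let $J$ be the set of simple affine roots that do not vanish at $x$. Their coroots give an exact sequence
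\[
0\to\Z\to\Z[J]\to\pi_1(M)\to0 .
\]
Up to the Weyl group of $M$, each Galois element preserves the alcove. So this is a sequence of Galois modules, and we take $P=\Z[J]$.

The group $S(F)$ is bounded, so its elements lift to elements of $\wt M(F)$ whose images in the factors $F_\lambda^*$ are units. The units are generated by lifts $b$ of uniformizers of the residue field. The residue field of $\bigcup_nF_\lambda(\sqrt[n]{-b})$ is perfect of cohomological dimension $\le1$. By Steinberg's theorem $M$ is quasi-split over some $F_\lambda(\sqrt[n]{-b})$. Hence $b\in\cN$.

\medskip
\emph{Case 2: $G_{\bF}$ is quasi-split but not split.} Here $H$ is a maximal torus. Inertia acts on its roots through a group of diagram automorphisms, of order $2$ for $E_6$ and of order $3$ or $6$ for $D_4$. The fixed roots form a Galois-stable subsystem, of type $D_4$ or $A_2$ respectively. Let $M\supseteq H$ be the corresponding subgroup. Then $\pi_1(M)$ is a lattice of rank $2$, and the other coroots map to the vertices of a regular hexagon.

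If the Galois group permutes the three diagonals transitively, let $\lambda$ be a vertex. This is always so for $D_4$. Otherwise some diagonal is stable. We then add its roots to $M$, so that $M_\der$ has type $D_5$, and let $\lambda$ generate $\pi_1(M)\cong\Z$.

Let $P$ be the free abelian group on the orbit of $\lambda$. Either $P=\pi_1(M)$, or the orbit is the set of rays of the fan of $\mathbb P^1$, $\mathbb P^2$ or the sextic del Pezzo surface. So $C\to M/M_\der$ is a flasque resolution. It is onto on $F$-points, because tori of dimension $\le2$ are rational \cite{CTS}. Hence $\wt M(F)\to M(F)$ is onto, and Lemma~\ref{normlemma}(ii) applies.

\medskip
\emph{Case 3: $G_{\bF}$ appears in the table.} The root groups of the longest roots of $\Phi$ generate an $F$-subgroup $G_0\supseteq S$, of type $A_1$, $A_2$ or $D_4$ respectively, which commutes with $H_\der$. The group $M=G_0H_\der=M_{\rm sc}/\mu$ contains $H$, and $\mu$ has order $2$, $3$ or $4$ respectively. We show that $M(F)/R=1$. By (\ref{normpr}), extensions of degree prime to $|\mu|$ are allowed.

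\emph{Type $E_6$.} After an extension of $2$-power degree, the three factors of $M$ are defined over $F$ and $\mu=\mu_3$. Apply Lemma~\ref{normlemma}(ii) with $P=\Z$.

\emph{Type $D_4$.} Pass to the cubic extension attached to $G$. Then
\[
M_{\rm sc}=\SL_1(Q_0)\times\SL_1(Q_1)\times R_{F'/F}\SL_1(Q'),\qquad \cor\,Q'=Q_0+Q_1,
\]
where $F'/F$ is a quadratic \'etale algebra. Take $P=\Z$. If $F'$ is split, Lemma~\ref{normlemma}(ii) applies. Otherwise, by (\ref{table}), $F'/F$ is unramified and does not split $Q_0+Q_1$, which is a Tits algebra of $G$.

Let $B=\langle Q_0,Q_1\rangle$, so that $\nu(\wt M(F))\subseteq B^\perp$. The group $B^\perp$ has index at most $4$ in $F^*$, and $N_{F'/F}(F'^*)$ has index $4$. They are not equal, for otherwise $F'$ would split $B$ by (F1) and (F3). So $B^\perp$ is generated by elements $c$ that are not norms from $F'$. By Lemma~\ref{single}, such a $c$ is a norm from a field $L$ splitting $B$, and $L$ does not contain $F'$. Over $L$ we have $\cor\,Q'=0$. Lemmas~\ref{quad} and~\ref{normlemma}(i) now give $c\in\cN$.

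\emph{Type $E_7$.} Geometrically, $\mu$ is the group of triples with product $1$ in the centre $\mu_2^3$ of $H_\der$. Let $\lambda_{ij}$ be the element of $\pi_1(M)$ that is nontrivial in the factors $i$ and $j$. After an extension of odd degree, the first factor is defined over $F$. If the other two are interchanged, apply Lemma~\ref{normlemma}(ii) to the lattice $P$ with basis $\lambda_{12},\lambda_{13}$.

Otherwise $H_\der=\prod_{i=1}^3\SL_1(Q_i)$. The $56$-dimensional representation shows that $Q_1+Q_2+Q_3$ is the Tits algebra of $G$, so it is nonzero. The adjoint representation shows that the Tits algebras attached to $\lambda_{ij}$ are $Q_i$, $Q_j$ and $Q_i+Q_j$. Put $B_{ij}=\langle Q_i,Q_j\rangle$. By Lemmas~\ref{single} and~\ref{normlemma}(i), for $c\in B_{ij}^\perp$ the class $\lambda_{ij}(c)\in H^1(F,\mu)$ comes from $RM(F)$.

An element of $M(F)$ has a class $(c_1,c_2,c_3)\in H^1(F,\mu)$ with $c_1c_2c_3=1$ and $c_i\cup Q_i=0$. If $Q_1\ne Q_2$, then $B_{13}\cap B_{23}=\langle Q_3\rangle$. If $Q_1=Q_2$, then $c_3\cup Q_1=0$. In both cases
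\[
c_3\in(B_{13}\cap B_{23})^\perp=B_{13}^\perp B_{23}^\perp ,
\]
where the equality follows from (F3). So we may assume $c_3=1$. Then the class is $\lambda_{12}(c_1)$ with $c_1\in B_{12}^\perp$. This completes the proof of Theorem~\ref{main3}. \qed

\section{Exceptional groups: monomial valuations}\label{sec6}

\begin{thm}\label{allval}
Let $K$ and $w$ be as in $(\ref{val})$. A locally trivial torsor $X$ under a simply connected $K$-group $G$ has a point over $F=K_w$.
\end{thm}

By Proposition~\ref{rankone} and Shapiro's lemma, we may assume that $w$ is monomial and $G$ is absolutely simple. By Proposition~\ref{monoprop}(ii), $r(X_F)=0$. In view of Theorem~\ref{classical}, we may assume that $G_F$ is exceptional. We use the notation of (\ref{table}) and (\ref{building}).

Let $\sigma$ be the Frobenius automorphism of $\bF/F$. The set $X(\bF)$ is nonempty by Theorem~\ref{ctgp} and Lemma~\ref{e8}. A point $x_0$ of it, with $\sigma(x_0)=x_0b$, gives an element $\sigma'=b\sigma$ of $G(\bF)\rtimes\langle\sigma\rangle$. This is the Frobenius of the twisted group $G'=\mathrm{Aut}_G(X)$. Changing $x_0$ conjugates $\sigma'$, and $X(F)\neq\emptyset$ if and only if $\sigma'$ is conjugate to $\sigma$. Here and below, conjugation is by $G(\bF)$. The letters $\tau,\tau'$ denote conjugates of $\sigma$ or $\sigma'$.

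\subsection{A normal form for Frobenius}

The first lemma is a substitute for Lang's theorem in parahoric groups.

\begin{lemma}\label{lang}
Suppose that $\tau$ fixes $x\in\cA$, and that $u\in U_x$ is such that $u\tau$ normalizes $S$. Then $\tau$ is conjugate to an element of $H_b\,u\tau$.
\end{lemma}
\begin{proof}
Let $V$ be the extension to $\bF$ of a faithful representation of the $F$-form defined by $\tau$. Write $u$ as a product of root elements $u_i$ fixing $x$. Choose $s_0\in S(\breve\cO)$ whose reduction separates the weights of $V$. The group $\Pi$ generated by $\tau$, $s_0$ and the $u_i$ is bounded. By (B4) for the building of $\mathbf{GL}(V)$, it preserves a norm on $V$ that has an orthogonal basis. The weight spaces are then orthogonal, and $S(\breve\cO)$ acts by isometries.

Linear isometries act on the associated graded space through a product of general linear groups over $\overline\F_p$. The images of the $\Pi$-conjugates of $S(\breve\cO)$ are tori, so they generate a closed connected $\tau$-stable subgroup $\mathsf G$. For a suitable cocharacter $\lambda$ of $S$, the commutators $\lambda(t)\bar u_i\lambda(t)^{-1}\bar u_i^{-1}\in\mathsf G$ tend to $\bar u_i^{-1}$ as $t\to0$. So $\bar u\in\mathsf G$. By Lang's theorem for $\mathsf G$, the element $\tau$ is conjugate to $vu\tau$ with $\|v-1\|<1$.

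For $\varepsilon<1$ put $G_\varepsilon=\{g\in G(\bF)\mid\|g-1\|\le\varepsilon\}$. Since $\bF$ is complete, it suffices to prove the following. If $v\in G_\varepsilon$ and $\tau_1\in H_b\,u\tau$ is an isometry, then $v\tau_1$ is $G_\varepsilon$-conjugate to an element of $G_{\varepsilon^2}(H\cap G_\varepsilon)\tau_1$.

The map $g\mapsto g-1$ embeds $G_\varepsilon/G_{\varepsilon^2}$ in an additive group which is killed by some $p^k$ and graded by the weights of $S$. Let $B\subseteq G_\varepsilon/G_{\varepsilon^2}$ consist of the elements whose component of weight zero vanishes. The big cell decomposition gives $v=v_1h$ with $h\in H\cap G_\varepsilon$ and $\bar v_1\in B$. We must show that $\bar v_1\in(\tau_1-1)B$.

Write $\tau_1=a\tau$. As $F^\nr$ is dense in $\bF$, some power of $\tau$ fixes $\bar v_1$ and fixes $a$ modulo $\varepsilon$. Every linear isometry has finite order modulo $\varepsilon$. So some power $\tau_1^m$ fixes $\bar v_1$, and we may assume that it acts trivially on the characters of $S$.

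Let $\lambda$ be a cocharacter of $S$ that pairs nontrivially with all nonzero weights of $\mathrm{End}(V)$. By Zsigmondy's theorem there are arbitrarily large primes $\ell$ such that the order of $q^m$ modulo $\ell$ is divisible by $p^k$. Conjugation by $\lambda(\zeta_\ell)$ makes $B$ a module over $R=\Z[\zeta_\ell]/p^k$, and $\tau_1^m$ is semilinear for $\varphi:\zeta_\ell\mapsto\zeta_\ell^{q^m}$. The group $\langle\varphi\rangle$ permutes a basis of $R$ freely, and the trace of $1$ is zero. So $1=(\varphi-1)(c)$ for some $c\in R$, and $\bar v_1=(\tau_1^m-1)(c\bar v_1)$.
\end{proof}

Say that $\tau$ is \emph{in normal form} if it normalizes $S$ and its fixed space $\cA^\tau$ is nonempty and contained in no wall.

\begin{lemma}\label{normal}
{\rm(i)} Every $\tau$ has a conjugate in normal form.

{\rm(ii)} If $\tau$ and $\tau'$ are conjugate and both in normal form, then their images in $\wt W\rtimes\langle\sigma\rangle$ are conjugate under $\wt W$.
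\end{lemma}
\begin{proof}
(i) By (B4), after conjugation $\tau$ fixes some $x\in\cA$. By (B1) and (B2), $u\tau$ normalizes $S$ for some $u\in U_x$. By Lemma~\ref{lang}, we may assume that $\tau$ normalizes $S$, with $\cA^\tau$ nonempty and of the largest possible dimension. Suppose that some walls contain $\cA^\tau$. The finite reflection group they generate is transitive on its chambers. So it has an element, with lift $u\in U_x$ for $x\in\cA^\tau$, such that $u\tau$ stabilizes a chamber. Then $u\tau$ fixes $\cA^\tau$ and a point of the open chamber. By Lemma~\ref{lang} this contradicts maximality.

(ii) Let $\tau=g\tau'g^{-1}$. There are only countably many walls, so we can choose $x\in\cA^\tau$ and $x'\in\cA^{\tau'}$ lying on no wall. Each element of $U_x$ fixes a neighbourhood of $x$ in $\cA$. Hence every apartment through $x$ coincides with $\cA$ near $x$. Likewise, every apartment through $y=gx'$ coincides with $g\cA$ near $y$.

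Let $\cA_1$ be an apartment containing $x$ and $y$. As $\tau$ fixes both points, $\tau\cA_1$ coincides with $\cA_1$ near both. By (B1) there is an affine automorphism $\phi$ of $\cA_1$ that agrees with $\tau$ near $x$ and near $y$. Choose elements $g_1:\cA\to\cA_1$ and $g_2:g\cA\to\cA_1$ as in (B1). On $\cA$ we have $g_1^{-1}\phi g_1=\tau$ and $(g_2g)^{-1}\phi(g_2g)=\tau'$, since these affine maps agree on open sets. The element $g_1^{-1}g_2g\in N(\bF)$ gives the required conjugation.
\end{proof}

By (i) we can choose $S$ so that $\sigma$ itself is in normal form; this is the choice understood in (ii). Then $S$, $H$ and $N$ are defined over $F$. The torus $C=H/H_\der$ is of the form $\prod_iR_{L_i/\bF}\Gm$ over $\bF$. Since $H^1(\bF,H_\der)=1$, the translation subgroup of $\wt W$ is
\[
\Lambda=H(\bF)/H_b=\textstyle\bigoplus_iw(L_i^*).
\]

\begin{lemma}\label{walls}
If $\Phi$ has rank $\ge2$, every reflection in $\wt W$ is the reflection in a wall. If $\Phi=BC_1$, the reflections in walls form exactly three of the four conjugacy classes of reflections.
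\end{lemma}
\begin{proof}
Two reflections with linear part $s_a$ differ by some $y\in\Lambda\cap\mathbb Ra^\vee$. In the root systems of rank $\ge2$ that occur, $a$ has a Weyl conjugate at angle $\pi/3$. The corresponding conjugate $y'$ of $y$ satisfies $(1-s_a)y'=y$. So the two reflections are conjugate.

If $\Phi=\{\pm a,\pm2a\}$, then $\wt W=\Gamma\rtimes\{\pm1\}$ has abelianization $(\Z/2)^3$. By (B3), at least three classes come from walls. Use $a$ as a coordinate on $\cA$, and normalize the valuation $\varphi$ of the root group $U_a$ so that its values on $U_{2a}\smallsetminus1$ are $\frac12\Gamma$. The centres of the reflections then form $\frac14\Gamma$. Suppose that all are walls. Choose $u_1,\dots,u_{12}\in U_a(\bF)$ whose values represent $(\frac14\Gamma\smallsetminus\frac12\Gamma)/\Gamma$. The space $U_a/U_{2a}$ has dimension $8$. So a nonempty product of $S(\bF)$-conjugates of distinct $u_i$ lies in $U_{2a}$. The factors have distinct values, so the value of the product is their minimum. This is not in $\frac12\Gamma$, a contradiction.
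\end{proof}

\subsection{Proof of Theorem \ref{allval}}

Choose $x_0$ so that $\sigma'=n\sigma$ is also in normal form, with $n\in N(\bF)$.

\medskip
\emph{Step 1: we may assume $n\in H_b$.} We compare $w$ with a nearby valuation. The orbit $Y=x_0N$ is an $N$-torsor over $F$. The variety of pairs $(S,Y)$ is homogeneous under $G\times G'$. The orbits of rational points are open and the $K^h$-points are dense. So after enlarging $K$ we may assume that $S$ and $Y$ are defined over $K$, and that $K\supseteq\mu_{q-1}$.

Put $K_m=K(\mu_{q^m-1})$. Taking $K$ and $m$ large, and moving $x_0$ inside $Y(\bF)$, we arrange the following.
\begin{itemize}
\item The point $x_0$ lies in $Y(K_m)$, and $S$ splits over $K_m$.
\item The fields $L_i$ and the division algebras defining $H_\der$ descend to $K_m$, together with the descriptions of $C$ and $H_\der$, and satisfy the hypothesis of Lemma~\ref{spread}.
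\item There is a finitely generated $\sigma$-stable subgroup $N_0\subseteq N(K_m)$ that contains $n$ and maps onto $\wt W$.
\item If $\Phi=BC_1$, each of the three classes of Lemma~\ref{walls} is represented in $N_0$ by the reflection attached to an element of $U_a(K_m)$.
\end{itemize}
By Proposition~\ref{monoprop}(iii), choose an irrational $\rho'$ very close to $\rho$ such that $X$ has a point over $F'=F(\rho')$. By Lemma~\ref{spread}, $S$ is a maximal split torus over $\bF'$, and the homomorphism from $N_0\cap H$ to $\bigoplus_i\Q^2$ is the same for both valuations. So $N_0$ maps onto the group $\wt W'$ attached to $F'$, with the same kernel. We obtain a $\sigma$-equivariant isomorphism $\wt W\cong\wt W'$. By Lemma~\ref{walls}, it matches the reflections in walls.

Being in normal form depends only on these data. Indeed, $\cA^\tau\neq\emptyset$ if and only if $\tau$ has finite order in $\mathrm{Aut}(\wt W)$. A reflection $s$ then fixes $\cA^\tau$ pointwise if and only if $s$ centralizes $\Lambda^\tau$ and $\langle s,\tau\rangle$ has finite image in $\mathrm{Aut}(\wt W)$. So $\sigma$ and $n\sigma$ are in normal form over $\bF'$. There they are conjugate, because $X(F')\neq\emptyset$. By Lemma~\ref{normal}(ii), their images are conjugate under $\wt W'\cong\wt W$. Changing $x_0$ by an element of $N_0$ gives $n\in H_b$.

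\medskip
\emph{Step 2: $X_F$ comes from a torsor under $H_\der$.} Now $x_0H$ is an $H$-torsor over $F$, and we must show that the induced $C$-torsor is trivial. Its cocycle has values in the maximal bounded subgroup of $C(F_m)$, where $F_m=FK_m$. By the theorems of Lang and Hensel, it suffices to find a smooth $\cO$-model of $C$, with connected fibres, for which the cocycle is integral.

If $C$ splits over $\bF$, it extends to an $\cO$-torus. Otherwise $G_{\bF}$ is quasi-split of outer type, and $C$ is the twist by an element of the relative Weyl group of $(R_{L/F}\Gm\times\Gm)^j$. Here $([L:F],j)$ is $(2,2)$ or $(3,1)$. The simple reflections act by products of powers, inclusions and norms. So they act on $(R_{\cO'/\cO}\Gm\times\Gm)^j$ for every finite $\cO$-order $\cO'$ in $L$. For $\cO'$ large enough, the twist of this group scheme is a suitable model.

\medskip
\emph{Step 3: conclusion.} If $G_{\bF}$ is quasi-split, then $H_\der=1$ and we are done. Otherwise it is enough to show that $X_F$ comes from an $F$-simple classical subgroup generated geometrically by root groups. For then the torsor under this subgroup has trivial Rost invariant, by (\ref{rost})(a) and (F1), and Theorem~\ref{classical}(i) applies.

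In type $D_4$, the group $H_\der$ is $F$-simple because $G_F$ is trialitarian.

In type $E_7$, suppose that $H_\der$ is not $F$-simple. Then it has a factor $G_1=\SL_1(Q)$, whose centralizer $G_2$, of type $D_6$, contains the other factors. The kernel $\mu_2$ of $G_1\times G_2\to G$ maps onto the centre of $G_1$, and $H^1(F,\mu_2)\to H^1(F,G_1)$ is onto. So $X_F$ comes from $G_2$.

In type $E_6$, the linear part of $\sigma$ on $\cA$ lies in the Weyl group $W$ of type $G_2$. Suppose first that its order is at most $2$. Then it stabilizes a pair of opposite long roots. The centralizer of the corresponding subgroup of type $A_1$ is an $F$-group of type $A_5$ containing $H_\der$, and we are done.

It remains to exclude the possibility that $\cA^\sigma=\{x\}$ and that a power of $\sigma$ is a rotation $\omega$ of order $3$ about $x$. The centres of the rotations of order $6$ in $\wt W$ form one $\Lambda$-orbit, which is stable under $\wt W$ and $\sigma$. With one of them as origin, $\wt W=\Lambda\rtimes W$ and $x\in(1-\omega)^{-1}\Lambda$. We have $\Lambda=X_*(C)\otimes\Gamma$, and $(1-\omega)^{-1}X_*(C)/X_*(C)$ has order $3$. For a reflection $s\in W$, one of the two reflections $\pm s$ acts trivially on this group. So $x$ is fixed by a reflection in $\wt W$. By Lemma~\ref{walls} it lies on a wall, which contradicts the normal form. \qed

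\section{Proofs of the main theorems}\label{sec7}

\subsection{Approximation of $R$-trivial elements}

For simply connected groups, a result of the following kind appears in \cite[Thm.~5.1]{WA}. We give a proof in the form we need. It uses combs, as in Koll\'ar's work \cite{Ko}.

\begin{prop}\label{wa}
Let $E_1,\dots,E_r$ be the completions of a field $E$ at inequivalent discrete valuations, and let $G$ be a connected reductive $E$-group. The closure of $G(E)$ in $\prod_iG(E_i)$ contains $\prod_iRG(E_i)$.
\end{prop}
\begin{proof}
It suffices to approximate $(\gamma(0),1,\dots,1)$, where $\gamma\in G(E_1(t))$ is regular at $0$ and $\infty$ and $\gamma(\infty)=1$. By the implicit function theorem we may perturb $\gamma$ so that it is defined over a finite extension $E(a)\subseteq E_1$. Let $O=E[s]_{(s)}$, and let $\Sigma$ be the blow-up of $\mathbb P^1_O$, with coordinate $T$, at the closed point $(T,s)=(a,0)$. Geometrically, its special fibre is a comb with one tooth for each conjugate $a_j$ of $a$.

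Let $\gamma_j$ be the corresponding conjugate of $\gamma$, evaluated at $(T-a_j)/s$. The polar divisors $\Delta_j\subseteq\Sigma$ of the $\gamma_j$ are disjoint. Moreover $\gamma_j=1$ on the handle, on the other teeth and along $T=\infty$. Consider the maps $h$ to $G$, defined locally off $\bigcup\Delta_j$, such that $\gamma_j^{-1}h$ is regular along $\Delta_j$ for all $j$. They form a $G$-torsor on $\Sigma$, which is defined over $E$ by Galois descent. On the comb it has the section $h_0$ equal to $\gamma_j$ on the $j$-th tooth and to $1$ on the handle.

The $O$-scheme of sections equal to $1$ along $T=\infty$ is \'etale at $h_0$, because $\cO(-\infty)$ has no cohomology on the comb. Its geometric fibres have at most one point, because $G$ is affine. So $h_0$ extends to a section over $O$. This is an $E$-rational map from a rational surface to $G$, equal to $\gamma$ on a tooth and to $1$ on the handle. Weak approximation on this surface finishes the proof.
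\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

By twisting, it suffices to show that a locally trivial $G$-torsor $X$ has a $K$-point.

\newpara \emph{Reductions.} In the local henselian case we may assume that $A$ is normal, and then, by Artin approximation, that it is complete. The torsor remains locally trivial after completion. Indeed, a divisorial valuation of the new field restricts on $K$ either to a divisorial valuation or to the trivial one. In the latter case its residue field is a $p$-adic field containing $K$, and Kneser's theorem and Hensel's lemma provide a local point.

By Cohen's structure theorem and Weil restriction, we may now assume that $K=\Q_p(x)$ and $A=\Z_p$, or that $A=\Z_p[\![x]\!]$. Our models $\cX$ will be obtained by blowing up closed points of $\mathbb P^1_{\Z_p}$, or of $\mathrm{Spec}\,A$ (at least once). They satisfy $H^1(\cX,\cO_\cX)=0$.

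\newpara \emph{Choice of a model.} Call a closed point $P$ of a model \emph{bad} if $X$ has no point over the fraction field of the henselization $\cO^h_{\cX,P}$. For each component of the closed fibre, $X$ has a point over the henselization of $K$ at that component. This point is defined over the function field of an \'etale neighbourhood that has a section over a dense open subset of the component. So each model has only finitely many bad points.

Blow up all bad points, and repeat. Suppose that the process does not stop. By K\"onig's lemma there is an infinite chain of infinitely near bad points. The union of their local rings is the ring of a valuation $w$ \cite[Lemma~12]{Ab}. Its residue field is algebraic over $\F_p$, and $X$ has no point over the henselization at $w$. If $w$ has rank $2$, it refines a divisorial valuation, which contradicts local triviality. If $w$ has rank $1$, this contradicts Theorem~\ref{allval}. So there is a model $\cX$ with no bad point.

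\newpara \emph{Patching.} Let $\mathcal P$ be a finite set of closed points that meets every component of the closed fibre and contains all its crossing points. Let $R_1=\prod_{P\in\mathcal P}\widehat\cO_{\cX,P}$. Let $R_2$ be the ring of the formal completion of $\cX$ along the complement of $\mathcal P$ in the closed fibre. Let $R_0$ be the product of the complete discrete valuation rings of the branches of the closed fibre at the points of $\mathcal P$. Write $F_i$ for the total ring of fractions of $R_i$. Then $F_1\cap F_2=K$ inside $F_0$ (\cite[Prop.~6.3]{HH}, \cite[\S3]{HHK2}). By the choice of $\cX$, for $\mathcal P$ large there are points $x_1\in X(F_1)$ and $x_2\in X(F_2)$.

The set $G(F_1)G(F_2)$ contains a neighbourhood of $1$ in $G(F_0)$. We recall the argument (cf.\ \cite[\S3]{GP1}). Let $\mathfrak m$ be the maximal ideal of $A$. The vanishing of $H^1(\cX,\cO_\cX/\mathfrak m\cO_\cX)$ gives $R_0=R_1+R_2+\mathfrak mR_0$. By completeness, $\mathfrak m^nR_0=\mathfrak m^nR_1+\mathfrak m^nR_2$ for all $n$. Since $G$ is unirational, there is a $K$-rational map $\phi:\mathbb A^d\dashrightarrow G$, \'etale at $0$, with $\phi(0)=1$. Near $0$ we have $\phi(u)\phi(v)=\phi(f(u,v))$ for a convergent series $f=u+v+(\text{higher terms})$. For $n$ large and $y\in\mathfrak m^nR_0^d$, successive approximation solves $f(u,v)=y$ with $u\in\mathfrak m^nR_1^d$ and $v\in\mathfrak m^nR_2^d$.

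The factors of $F_0$ are $2$-local fields, and they are completions of the factors of $F_1$. By Theorem~\ref{main3} and Proposition~\ref{wa}, $G(F_1)$ is dense in $G(F_0)$. Hence $G(F_0)=G(F_1)G(F_2)$. Write $x_2=x_1g_1g_2$ with $g_i\in G(F_i)$. Then $x_1g_1=x_2g_2^{-1}$ is a point of the affine variety $X$ with coordinates in $F_1\cap F_2=K$. \qed

\end{document}
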